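\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\bx}{\mathbf x}
\newcommand{\p}{\partial}\newcommand{\ls}{\lesssim}\newcommand{\ol}{\overline}
\newcommand{\av}{\operatorname{av}}\newcommand{\grad}{\operatorname{grad}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
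\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\title[Periodic quasilinear Schr\"odinger equations]{The regularity threshold for the periodic Euler--Korteweg and quasilinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Cauchy problem on the circle for Hamiltonian quasilinear Schr\"odinger equations whose energy is quadratic in the gradient. The class contains the Euler--Korteweg system with arbitrary capillarity and pressure. We prove \emph{local well-posedness} for large data in $H^s(\T)$, $s>\frac43$, with a flow that is H\"older continuous in weaker norms. For the Euler--Korteweg system the previous range was $s>\frac52$. We also prove that $\frac43$ is \emph{sharp} for this statement: unless an explicit coefficient vanishes identically, every H\"older estimate for the flow fails below $H^{\frac43}(\T)$, with any loss of derivatives and on any time interval. This applies in particular to the energy space. The threshold comes from a four-wave resonance, and it differs from the exponent $1$ reached by Ifrim and Tataru on the line.
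\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setting}
A compressible fluid with internal capillarity is described by the Euler--Korteweg system
\begin{equation}\label{EK}
\varrho_t+(\varrho\mathsf v)_x=0,\qquad
\mathsf v_t+\mathsf v\mathsf v_x+g(\varrho)_x=\big(K(\varrho)\varrho_{xx}+\tfrac12K'(\varrho)\varrho_x^2\big)_x .
\end{equation}
Here $\varrho>0$ is the density, $\mathsf v$ is the velocity, and $g$ and $K>0$ are smooth. When $\varrho K(\varrho)$ is constant, the Madelung transform turns \eqref{EK} into a semilinear Schr\"odinger equation. For all other laws, including constant capillarity, the dispersion depends on the solution.

We treat \eqref{EK} as a case of
\begin{equation}\label{QNLS}
u_t=i\,a(u)\Big(u_{xx}+(\p_z\log\rho)(u)\,u_x^2-2(\rho^{-1}\p_{\bar z}V)(u)\Big),\qquad u(0)=u_0\in H^s(\T),
\end{equation}
where $\T=\R/2\pi\Z$, the unknown takes values in an open set $\Omega\subset\C$, and $a,\rho:\Omega\to(0,\infty)$ and $V:\Omega\to\R$ are smooth. This is the Hamiltonian flow of the conserved energy
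\[
E[u]=\int_\T \tfrac12\rho(u)|u_x|^2+V(u)\,dx
\]
for the area form with density $\rho/a$. Isothermal coordinates bring to this form every Hamiltonian flow with values in a symplectic planar domain whose energy density is a positive quadratic form in $u_x$ plus a potential.

To recover \eqref{EK}, remove the mean of $\mathsf v$ by a Galilean transformation, write $\mathsf v=\phi_x$, and take
\begin{equation}\label{dict}
u=\int^\varrho\!\sqrt{K(\varrho')/\varrho'}\,d\varrho'+i\phi,\qquad a=\sqrt{\varrho K},\qquad \rho=\varrho,\qquad dV/d\varrho=g .
\end{equation}
Both equations then read $u_t=iau_{xx}+\frac i2u_x^2-ig$.

\subsection{Different phenomena: the circle vs.\ the line}
On $\R$, Ifrim and Tataru \cite{IT} proved that cubic quasilinear Schr\"odinger equations, such as
\begin{equation}\label{model}
u_t=i(1+|u|^2)u_{xx},
\end{equation}
are well-posed for small data in $H^s$, $s>1$, with Lipschitz dependence in $L^2$. On the line, waves of very different frequencies cross once. On the circle they keep meeting, and resonances accumulate.

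The following heuristic shows which resonance matters. Two waves with frequencies $n$ and $k-n$, where $k\ll n$, modulate the dispersion at space frequency $k$ and time frequency about $2n^2$. The modulation travels at the group velocity of a wave of frequency $N\approx n^2/k$. For data of unit size in $H^s$ and $k\sim1$, the coupling has strength
\[
N^2\cdot N^{-s}\cdot n^{-s}\sim n^{4-3s}.
\]
This is bounded exactly when $s\ge\frac43$.

\subsection{Main results}
We first fix the notion of well-posedness. As in \cite{IT}, rough solutions are the unique limits of smooth ones.

\begin{definition}\label{def:wp}
Let $s\geq1$. We call \eqref{QNLS} \emph{H\"older well-posed} in $H^s(\T)$ if the following holds. For each open $\mathcal O\Subset\Omega$ and each $R>0$, put $\mathcal B=\{u_0:\|u_0\|_{H^s}<R,\ u_0(\T)\subset\mathcal O\}$. Then there are $T,\vartheta,C>0$ such that:
\begin{enumerate}
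\item each smooth $u_0\in\mathcal B$ has a unique smooth solution on $[0,T]$;
\item the map $u_0\mapsto u$ has a unique continuous extension $\mathcal B\to C([0,T];H^s)$, and its values solve \eqref{QNLS} in the sense of distributions;
\item $\|u-\tilde u\|_{C([0,T];H^1)}\le C\|u_0-\tilde u_0\|_{L^2}^\vartheta$ for all $u_0,\tilde u_0\in\mathcal B$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:wp}
For every $s>\frac43$, the equation \eqref{QNLS} is H\"older well-posed in $H^s(\T)$.
\end{theorem}

Below $\frac43$, even a much weaker form of (3) is false.

\begin{theorem}\label{thm:ill}
Suppose that $z_*\in\Omega$ satisfies
\begin{equation}\label{nondeg}
\p_z\big(\rho^{-1}\p_z\sqrt a\big)(z_*)\ne0 .
\end{equation}
Let $s<\frac43$, $m\in\mathbb N$ and $\vartheta>0$. There are times $t_j\to0$ and smooth solutions $u_j,\tilde u_j$ on $[0,t_j]$, whose data converge to the constant $z_*$ uniformly and in $H^s$, such that
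\[
\frac{\|u_j-\tilde u_j\|_{C([0,t_j];H^{-m})}}{\|u_j(0)-\tilde u_j(0)\|_{H^m}^\vartheta}\longrightarrow\infty .
\]
\end{theorem}

Under \eqref{dict} we have $\p_z=\frac{\varrho}{2a}\p_\varrho$ on functions of $\varrho$, so $\rho^{-1}\p_z\sqrt a=-\frac12\p_\varrho(\varrho K)^{-1/4}$. This gives the following.

\begin{corollary}
The system \eqref{EK} is locally well-posed for $(\varrho,\mathsf v)\in H^s(\T)\times H^{s-1}(\T)$ with $\varrho>0$ and $s>\frac43$. If $(\varrho K(\varrho))^{-1/4}$ is not affine, the instability of Theorem \ref{thm:ill} occurs for every $s<\frac43$. For $K=\varrho^\alpha$ this covers all $\alpha\ne-1,-5$.
\end{corollary}

\begin{remark}
For \eqref{model}, condition \eqref{nondeg} holds at every $z_*\neq0$. Hence the weak Lipschitz bound of \cite{IT} has no periodic analogue for $1<s<\frac43$, even for small data.
\end{remark}

\begin{remark}
We do not treat $s=\frac43$. Theorem \ref{thm:ill} excludes H\"older dependence, but it does not decide whether a merely continuous flow exists for some $s<\frac43$.
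\end{remark}

\subsection{About the proofs}
We move the strongest resonances into a linear flow that depends on the solution, and we estimate the rest by integrating by parts in time. For semilinear periodic equations this scheme is due to Takaoka and Tsutsumi \cite{TT}; see also \cite{Kwak}. Here it requires a change of both space and time variables, of the kind used in \cite{BBM,BP,FI,IT}. A Hasimoto-type gauge \cite{Has,CSU} then gives an equation without quadratic terms.

The main point is Proposition \ref{prop:lin}. We correct the linearized unknown by a primitive of the linearized momentum density. After this correction, all loss of derivatives lies in one quadrilinear form. With $r=s-1$, that form pairs a function having $r$ time derivatives with the time derivative of a function having $\frac{1+r}2$. As in Young's integral, it converges when $r+\frac{1+r}2>1$, that is, when $s>\frac43$. Dispersion is used only on time intervals of length (frequency)$^{-1}$, following \cite{BGT,KT}.

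For Theorem \ref{thm:ill} we linearize at a solution with two Fourier modes. The same form produces a $3\times3$ system with a large unstable eigenvalue. Its cubic characteristic equation is of the type known from free-electron lasers \cite{BPN}. The passage from high-frequency growth to the failure of H\"older estimates is in the spirit of \cite{Gre,Met}.

\subsection{About the literature}
On $\R^d$, general quasilinear Schr\"odinger equations were solved for smooth localized data by Kenig, Ponce and Vega \cite{KPV}. Marzuola, Metcalfe and Tataru lowered the regularity, reaching $s>2$ for one-dimensional cubic equations like \eqref{model}; see \cite{MMT}. The range $s>1$ for small data is from \cite{IT}. The Euler--Korteweg system on $\R^d$ was treated by Benzoni-Gavage, Danchin and Descombes \cite{BDD}.

On tori there is no local smoothing, and a structural assumption is needed. Feola and Iandoli \cite{FI} proved local well-posedness on $\T$ at high regularity. Iandoli \cite{Ian} reached $s>\frac d2+3$ on $\T^d$, for Hamiltonians that need not be quadratic in the gradient. The closest result to Theorem \ref{thm:wp} is that of Berti, Maspero and Murgante \cite{BMM}, who solved the irrotational Euler--Korteweg system on $\T^d$ for $s>\frac d2+2$. We know of no earlier work identifying the exponent $\frac43$.

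\subsection*{Organization of the paper}
Section \ref{sec:pre} contains the change of variables and the function spaces. The quadrilinear estimate is proved in Section \ref{sec:quad}, and the energy estimates in Section \ref{sec:energy}. Sections \ref{sec:wp} and \ref{sec:ill} prove the two theorems. The appendix recalls the theory of smooth solutions.

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
We write $\av g$ for the mean of $g$ on $\T$, and $\p^{-1}g$ for the primitive of $g-\av g$ with mean zero. We put $(z,v)=\Re\int\bar zv$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\T)}$. In mixed norms the time variable comes first.

The projection $P_{\le M}$ has a smooth even symbol, equal to $1$ on $[-M,M]$ and supported in $[-2M,2M]$. We set $P_1=P_{\le1}$ and $P_M=P_{\le M}-P_{\le M/2}$ for dyadic $M\geq2$. Finally,
\[
S=\p_\tau-i\p_y^2 .
\]

\subsection{Setting}
Give $\Omega$ the metric $\rho|dz|^2$, and identify a tangent vector $X$ with the complex number $\sqrt\rho\,dz(X)$. The metric becomes $\ip X{X'}=\Re(\bar XX')$. The covariant derivative along a map $U$ is $D=\p+i\eta(\p U)$, where $\eta$ is a real one-form. Put
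\[
\sigma=a^{-1/2}=e^f,\qquad p=\grad f,\qquad G=-ia\grad V,\qquad \omega(X,X')=\sigma^2\Im(\bar XX').
\]
Then \eqref{QNLS} reads $u_t=iaD_xu_x+G$. The Hessian of $f$ is symmetric, so $\nabla_Xp=h_0X+h\bar X$ with $h_0$ real. In coordinates, $\bar p=2\rho^{-1/2}f_z$ and $\bar h=2\p_z(\rho^{-1}f_z)$. Therefore
\begin{equation}\label{Gamma}
\Gamma:=\bar h-\tfrac12\bar p^2=-2\sigma\,\p_z(\rho^{-1}\p_z\sqrt a).
\end{equation}

Let $u$ be a smooth solution. Define $L(t)$, a time $\tau(t)$, a circle diffeomorphism $y=Y(t,x)$ and a map $U$ by
\[
L=\av\sigma(u),\qquad \tau=\int_0^tL^{-2},\qquad Y_x=\sigma(u)/L,\qquad u(t,x)=U(\tau,y).
\]
We take $Y(0,0)=0$ and fix $Y(t,0)$ below. Note that $L^{-1}=\av\sigma(U)^{-1}$, so $L$ is a function of $U$. Let $q$ be the tangent vector $U_y$, and set
\[
\theta(X)=\eta(X)+\tfrac12\ip p{iX},\qquad \kappa=\av\theta(q),\qquad\Theta=\p^{-1}\theta(q),\qquad F=\sigma^{1/2}e^{i\Theta}.
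\]

\begin{lemma}
One can choose $Y(t,0)$ so that $L^2Y_t=\ip p{iq}+b$ and
\begin{equation}\label{Ueq}
U_\tau+bq=i(D_yq+|q|^2p)+L^2G,
\end{equation}
where
\begin{equation}\label{B}
b=B-2\kappa,\qquad B=\p^{-1}\big(\Im(\Gamma q^2)+L^2\ip pG\big).
\end{equation}
\end{lemma}

\begin{proof}
Define $b$ by the first identity. Since $u_x=\sigma q/L$, we have
\[
U_\tau+L^2Y_t\,q=L^2u_t=i(D_yq+\ip pqq)+L^2G .
\]
The identity $\ip pqq+\ip p{iq}iq=|q|^2p$ gives \eqref{Ueq}. Next, $\p_y(L^2Y_t)=L^2\p_t\log Y_x$, which equals $L^2\ip p{u_t}$ up to a function of time. So, up to such a function,
\[
b_y=-\ip{D_yp}{iq}+\ip pq\ip p{iq}+L^2\ip pG=\Im(\Gamma q^2)+L^2\ip pG .
\]
We choose $\frac d{dt}Y(t,0)$ so that $\av b=-2\kappa$.
\end{proof}

From now on, \emph{implicit constants may depend on a compact subset of $\Omega$ containing the range of $U$, and on a bound for $\|q\|_{L^\infty L^4}$}. Thus $L^{\pm1}$, $F^{\pm1}$, $\kappa$, $\Theta$ and $\|B\|_{H^1}$ are bounded. The symbol $\cP_j$ denotes a polynomial in $q,\bar q$ with monomials of degrees $j,j-2,\dots$ and with coefficients smooth in $(U,L)$. By \eqref{Ueq}, every one-form $\zeta$ on $\Omega$ satisfies
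\begin{equation}\label{oneform}
\zeta(U_\tau)=\p_y\cP_1+\cP_2+b\cP_1 .
\end{equation}

For a vector field $w$ along $U$, put
\[
\cL w=D_\tau w+bD_yw-iD_y(D_yw+p\bar qw).
\]

\begin{lemma}[Gauge transform]\label{lem:gauge}
We have $F\cL w=(S+B\p_y+\cV)(Fw)$, where
\begin{equation}\label{V}
\cV=\cP_2+\p^{-1}\cP_3+\av(\cP_2+b\cP_1)+i\kappa(b+\kappa).
\end{equation}
In particular, $Q:=Fq$ solves
\begin{equation}\label{Qeq}
(S+B\p_y)Q=\cV_1Q+\cV_2\bar Q,\qquad \cV_1=-\cV-B_y+\cP_0,\quad \cV_2=e^{2i\Theta}\cP_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde D=D+\frac12p\,\ol{\p U}=\p+\frac12\p f+i\theta(\p U)$. Using \eqref{Ueq} in the first identity, we find
\[
D_\tau+bD_y=\tilde D_\tau+b\tilde D_y+\tfrac i2p\,\ol{D_yq}+\cP_2,\qquad
D_y(D_y+p\bar q)=\tilde D_y^2+\tfrac12p\,\ol{D_yq}+\cP_2 .
\]
Hence $\cL=\tilde D_\tau+b\tilde D_y-i\tilde D_y^2+\cP_2$. Moreover $F\tilde D_y=(\p_y+i\kappa)F$ and $F\tilde D_\tau=(\p_\tau+i\Phi)F$, where
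\[
\Phi=\theta(U_\tau)-\Theta_\tau=\av\theta(U_\tau)-\p^{-1}\big(d\theta(U_\tau,q)\big).
\]
The two-form $d\theta$ is a smooth multiple of $\omega$, and \eqref{Ueq} gives
\begin{equation}\label{stress}
\omega(U_\tau,q)=-\p_y\Sigma,\qquad\Sigma=\tfrac12\sigma^2|q|^2-L^2V .
\end{equation}
With \eqref{oneform}, this proves \eqref{V}. The coefficient of $\p_y$ is $b+2\kappa=B$. Finally, applying $D_y$ to \eqref{Ueq} gives $\cL q=-B_yq+L^2\nabla_qG$, which is \eqref{Qeq}.
\end{proof}

We shall also use
\begin{equation}\label{A}
A=cQ,\qquad c=2\Gamma F^{-2}.
\end{equation}

\subsection{Function spaces}
Fix $\frac13<r<\frac12$, so that $H^r\subset L^6$, and a time interval $I$ with $|I|\le1$. For smooth $v$ on $I\times\T$ and $\nu\in\{0,r\}$, define
\begin{align*}
\|v\|_Z&=\|v\|_{L^\infty H^r}+\|Sv\|_{L^\infty H^{r-1}},\\
\|v\|_{W^\nu}&=\|v\|_{L^\infty H^\nu}+\sup_{M}\inf_{v^M}\Big(M^{\frac76}\|P_{\le M}v-v^M\|_{L^\infty L^2}+M^{r-1}\|Sv^M\|_{L^4H^{\nu-r}}\Big).
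\end{align*}
Here $M$ is dyadic, and $v^M$ runs over smooth functions with frequencies in $[-2M,2M]$. Taking $v^M=P_{\le M}v$ shows that $\|v\|_{W^r}\ls\|v\|_Z$.

Below, $v^M$ denotes a choice for which the bracket is at most $2\|v\|_{W^\nu}$. Then
\[
\|v^M\|_{L^\infty H^\nu}+M^{\nu-1}\|Sv^M\|_{L^4L^2}\ls\|v\|_{W^\nu}.
\]
Since $v$ is smooth, we may and do take $v^M=P_{\le M}v$ for large $M$. All dyadic series below then converge in $C^\infty$.

\subsection{Basic estimates}
Write $[v]_n=\|v\|_{L^\infty L^2}+n^{-1}\|Sv\|_{L^4L^2}$.

\begin{lemma}\label{lem:str}
If $v$ has frequencies $\langle\xi\rangle\sim n$, then $\|v\|_{L^4L^\infty}\ls n^{1/4}[v]_n$. If $v$ and $v'$ have frequencies in $[\frac n4,4n]$ and $[-4n,-\frac n4]$ respectively, then $\|vv'\|_{L^2L^2}\ls[v]_n[v']_n$.
\end{lemma}

\begin{proof}
Consider first free solutions with unit $L^2$ norm, on an interval $J$ with $|J|\le1/n$. Then $\|v\|_{L^4_JL^\infty}\ls1$ by \cite{BGT}. Also $\|vv'\|_{L^2_JL^2}\ls n^{-1/2}$, as in \cite{MV}: for a fixed output frequency $k$, the time frequencies $\xi^2+(k-\xi)^2$ are $n$-separated.

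In general, Duhamel's formula gives the same bounds with the factors $N_J(v)=\|v\|_{L^\infty L^2}+\|Sv\|_{L^1_JL^2}$. Divide $I$ into $n$ equal intervals. H\"older's inequality gives $\sum_JN_J(v)^4\ls n[v]_n^4$, and both claims follow.
\end{proof}

Apply this to $P_nv^{2n}$, and use Bernstein's inequality for $P_n(v-v^{2n})$. We obtain
\begin{equation}\label{str}
\|P_nv\|_{L^4L^\infty}\ls n^{\frac14-r}\|v\|_{W^r},\qquad \|v\|_{L^4L^\infty}+\|v^M\|_{L^4L^\infty}\ls\|v\|_{W^r}.
\end{equation}

\begin{lemma}\label{lem:prod}
For smooth $g$ and $Q$,
\[
\|gQ\|_{W^r}\ls\big(\|g\|_{L^\infty L^\infty}+\|g_y\|_{L^4L^\infty}\big)\|Q\|_Z+\|Q\|_{L^\infty L^6\cap L^4L^\infty}\big(\|g\|_{L^\infty H^{1+r}}+\|g_\tau\|_{L^\infty H^{r-1}}\big).
\]
\end{lemma}

\begin{proof}
The $H^r$ norm is at most $C(\|g\|_\infty\|Q\|_{H^r}+\|Q\|_2\|g\|_{H^{1+r}})$. Put $g'=P_{\le M}g$ and $Q'=P_{\le4M}Q$, and take $(gQ)^M=P_{\le M}(g'Q)=P_{\le M}(g'Q')$. The error is bounded by $\|g-g'\|_3\|Q\|_6$, and $\|g-g'\|_3\ls M^{-7/6}\|g\|_{H^{1+r}}$. Each term of
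\[
S(g'Q')=g'SQ'+(Sg')Q'-2ig'_yQ'_y
\]
is bounded in $L^4L^2$ by $M^{1-r}$ times the stated right-hand side.
\end{proof}

\section{Quadrilinear estimates}\label{sec:quad}
In this section $Q,A,z,v$ are arbitrary smooth functions. The product $Av_y$ has no bound at fixed time when $A\in H^r$ and $v\in L^2$. Its bad part is, however, a time derivative.

\begin{lemma}\label{lem:dec}
Let $\|A\|_{W^r}=\|v\|_{W^0}=1$. Then $Av_y=g+\sum_{n\ge32}\p_\tau\zeta_n$, with $n$ dyadic, where $\|g\|_{L^4H^{-1}}\ls1$. Each $\zeta_n$ has frequencies at most $n/16$, and
\[
\|\zeta_n\|_{L^\infty L^1\cap L^2L^2}\ls n^{-1-r},\qquad\|\p_\tau\zeta_n\|_{L^4L^1\cap L^2L^2}\ls n^{1-r}.
\]
\end{lemma}

\begin{proof}
Let $A_n=P_nA$. From $A_nv_y=(A_nv)_y-(\p_yA_n)v$ we get
\[
\|(1-P_{\le n/32})(A_nv_y)\|_{H^{-1}}\ls\|A_n\|_\infty\|v\|_2 .
\]
For $n<32$ the same bound holds without the projection. By \eqref{str}, these terms can be put into $g$.

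In $P_{\le n/32}(A_nv_y)$ only the frequencies $\frac n4\le|\xi|\le4n$ of $v$ occur. Let $v_n$ be the restriction of $v^{4n}$ to these frequencies, and let $\fa_n=\p^{-1}P_nA^{2n}$. Then $[v_n]_n\ls1$ and $[\fa_n]_n\ls n^{-1-r}$. Replacing $A_nv_y$ by $\p_y\fa_n\,\p_yv_n$ under the projection costs $O(n^{-1/6})$ in $L^\infty L^1$, and $L^1\subset H^{-1}$. Now
\[
\p_y\fa_n\,\p_yv_n=\tfrac i2\big(S(\fa_nv_n)-(S\fa_n)v_n-\fa_nSv_n\big).
\]
Set $\zeta_n=\frac i2P_{\le n/32}(\fa_nv_n)$. The last two terms are $O(n^{-r})$ in $L^4L^1$, and $\|\p_y^2\zeta_n\|_{L^4H^{-1}}\ls n\|\fa_n\|_{L^4L^\infty}\ls n^{1/4-r}$. So these terms also go into $g$.

The $L^1_y$ bounds for $\zeta_n$ and $\p_\tau\zeta_n$ follow from the Cauchy--Schwarz inequality and $\p_\tau=S+i\p_y^2$. Only frequencies of opposite signs contribute to $\zeta_n$, so the $L^2L^2$ bounds follow from Lemma \ref{lem:str}. The terms of $\p_\tau\zeta_n$ containing $S$ are $O(n^{1/2-r})$ in $L^2L^2$ by Bernstein's inequality.
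\end{proof}

Define the real-linear operator
\[
\cM(Q,A)v=-Q\,\p^{-1}\Im(Av_y)+\p_y\big(\bar A\,\p^{-1}\Im(\bar vQ)\big).
\]
Integrating by parts, we have
\begin{equation}\label{form}
(z,\cM(Q,A)v)=\int\p^{-1}\Re(\bar zQ)\,\Im(Av_y)-\int\p^{-1}\Im(\bar vQ)\,\Re(Az_y).
\end{equation}

\begin{proposition}\label{prop:quad}
There is $\epsilon=\epsilon(r)>0$ such that, for each interval $J\subset I$,
\[
\Big|\int_J(z,\cM(Q,A)v)\,d\tau\Big|\ls|J|^\epsilon\|Q\|_{W^r}\|A\|_{W^r}\|z\|_{W^0}\|v\|_{W^0}.
\]
\end{proposition}

\begin{proof}
Normalize the four norms. By \eqref{form}, it suffices to bound $\int_J\int\Xi\,Av_y$, where $\Xi$ is $\p^{-1}(\bar zQ)$ or its conjugate. The two cases are identical. We use Lemma \ref{lem:dec}. By \eqref{str}, $\|\Xi\|_{L^4H^1}\ls1$, so $g$ contributes $O(|J|^{1/2})$. We claim that
\begin{equation}\label{claim}
\Big|\int_J\int\Xi\,\p_\tau\zeta_n\Big|\ls\min\big(|J|^{3/4}n^{1-r},\,n^{1-3r}\big).
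\end{equation}
As $r>\frac13$, summing \eqref{claim} proves the proposition.

The first bound follows from $\|\Xi\|_\infty\ls1$. For the second, let $k\le n/16$ be dyadic, and put
\[
M=n^2/k,\qquad z'=z^{4M},\qquad Q'=Q^M,\qquad\Xi_k=P_k\p^{-1}(\bar z'Q').
\]
We have $\|Q-Q'\|_2\ls M^{-r}$ and $P_k(\bar zQ')=P_k(\ol{P_{\le4M}z}\,Q')$. Bernstein's inequality therefore gives
\begin{equation}\label{sharp}
\|P_k\Xi-\Xi_k\|_{L^\infty L^2}\ls k^{-1/2}M^{-r}.
\end{equation}
Next,
\[
\p_\tau(\bar z'Q')=i\p_y\big(2\bar z'Q'_y-(\bar z'Q')_y\big)+\bar z'SQ'+\ol{Sz'}\,Q'.
\]
After applying $P_k\p^{-1}$, the four terms have $L^2L^2$ norms bounded by
\[
k^{1/2}M^{1-r},\qquad k,\qquad k^{-1/2}M^{1-r},\qquad k^{r-1/2}M^{1-r}.
\]
The second bound uses \eqref{str}. The fourth follows by duality from $\|Sz'\|_{L^4H^{-r}}\ls M^{1-r}$ and $\|Q'P_k\varphi\|_{H^r}\ls k^{r+1/2}\|\varphi\|_2$. Thus
\begin{equation}\label{flat}
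\|\p_\tau\Xi_k\|_{L^2L^2}\ls k^{1/2}M^{1-r},\qquad\|\Xi_k\|_\infty\ls1 .
\end{equation}
Use \eqref{sharp} for $P_k\Xi-\Xi_k$. For $\Xi_k$, integrate by parts in $\tau$ and use \eqref{flat}. The contribution of $P_k\Xi$ to \eqref{claim} is at most a constant times
\[
k^{-1/2}M^{-r}n^{1-r}+\big(k^{1/2}M^{1-r}+1\big)n^{-1-r}\ls k^{r-1/2}n^{1-3r}.
\]
This is summable in $k$ because $r<\frac12$.
\end{proof}

\section{Energy estimates}\label{sec:energy}
\subsection{A priori bound}
Let $\fm=(\fm_N)$ be a dyadic weight with $\fm_1=1$ and $2^r\le\fm_{2N}/\fm_N\le C$. Put $\|g\|_\fm^2=\sum\fm_N^2\|P_Ng\|_2^2$. The standard product, composition and commutator estimates \cite[Chapter 2]{BCD} hold for these norms with the same proofs:
\begin{gather*}
\|gg'\|_\fm\ls\|g\|_\infty\|g'\|_\fm+\min\big(\|g'\|_\infty\|g\|_\fm,\ \|g'\|_2\|\langle\p_y\rangle^{1/2}g\|_\fm\big),\\
\|\p^{-1}(gg')\|_\fm\ls\|g\|_2\|g'\|_\fm+\|g'\|_2\|g\|_\fm,\qquad
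\|\chi(g)\|_\fm\le C(\chi,\|g\|_\infty)(1+\|g\|_\fm),\\
\Big|\sum\fm_N^2\big(P_Ng,P_N(Bg_y)\big)\Big|\ls\big(\|B_y\|_\infty\|g\|_\fm+\|g\|_\infty\|B_y\|_\fm\big)\|g\|_\fm .
\end{gather*}
Here $\chi$ is smooth and $B$ is real.

\begin{lemma}\label{lem:en}
Smooth solutions satisfy $1+\|U_y\|_\fm\sim1+\|Q\|_\fm\gtrsim\|\Theta_y\|_\fm$ and
\begin{equation}\label{en}
\frac d{d\tau}\|Q\|_\fm^2\ls(1+\|Q\|_\infty^2)(1+\|Q\|_\fm^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbf U=(U,\Theta)$. Each of $U_y$, $q$, $Q$, $\Theta_y+\kappa$ is a real-linear function of any one of the first three, with coefficients smooth in $\mathbf U$. The product and composition estimates compare their norms up to an error
\[
C(1+\|\langle\p_y\rangle^{1/2}\mathbf U\|_\fm)\le\epsilon\|\mathbf U_y\|_\fm+C_\epsilon .
\]
Absorbing it gives the first claim. By \eqref{B} and \eqref{V}, each $g\in\{B_y,\cV_1,\cV_2\}$ then satisfies
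\[
\|g\|_\infty\ls1+\|Q\|_\infty^2,\qquad\|g\|_\fm\ls(1+\|Q\|_\infty)(1+\|Q\|_\fm).
\]
Now \eqref{en} follows from \eqref{Qeq} and the commutator estimate.
\end{proof}

\begin{proposition}\label{prop:apriori}
Let $U(0)$ be smooth, with range in $\mathcal O\Subset\Omega$ and $\|U(0)\|_{H^{1+r}}\le R$. There is $T_0=T_0(\mathcal O,R)>0$ such that the solution is smooth for $0\le\tau\le T_0$ and stays in a fixed compact subset of $\Omega$. Moreover,
\[
\|Q\|_Z+\|A\|_{W^r}\ls_R1,\qquad\sup_\tau\|U_y\|_\fm\ls_{R,\fm}1+\|U_y(0)\|_\fm .
\]
\end{proposition}

\begin{proof}
Assume that on $[0,T_0]$ we have $\|Q\|_{H^r}\le R'$, and that $U$ lies in a compact neighborhood of $\ol{\mathcal O}$. Write \eqref{Qeq} as
\begin{equation}\label{Qeq2}
SQ=-(BQ)_y+(B_y+\cV_1)Q+\cV_2\bar Q .
\end{equation}
Since $B\in H^1$ and $Q\in L^6$, this gives $\|Q\|_Z\le C(R')$. By \eqref{str}, $\int\|Q\|_\infty^2\,d\tau\le C(R')T_0^{1/2}$. Also $\|U_\tau\|_{H^{r-1}}\le C(R')$, so by interpolation $\|U(\tau)-U(0)\|_\infty$ is small when $T_0$ is small.

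For $R'$ large and then $T_0$ small, \eqref{en} improves both assumptions. It also gives the $\fm$-bounds. These control $u$ in $H^3$, so Lemma \ref{lem:smooth} continues the solution up to $T_0$.

Finally, $c$ is a smooth function of $(U,\Theta)$, and $\Theta_\tau=\theta(U_\tau)-\Phi$ is bounded in $H^{r-1}$. So Lemma \ref{lem:prod} bounds $A=cQ$.
\end{proof}

\subsection{Difference of two solutions}
Let $U^\mu$ be a family of smooth solutions, $C^1$ in a parameter $\mu$. A dot denotes $\p_\mu$ at fixed $(\tau,y)$. Let $w$ be the tangent vector $\dot U$, and put
\[
\cE=\|w\|_2+|\dot E| .
\]
The number $\dot E$ does not depend on time. Define a real periodic function $\psi$ and a number $\varpi(\tau)$ by
\[
\psi_y=\omega(w,q)-\varpi\sigma,\qquad\av(\sigma^{-1}\psi)=0 .
\]
Our unknown is
\[
v=F(w+\psi\beta),\qquad\beta=i\sigma^{-2}p .
\]
Since $\omega(\beta,q)=-f_y$, we have $\Im(\bar vQ)=(\sigma^{-1}\psi)_y+\varpi$. Hence
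\begin{equation}\label{psi}
\psi=\sigma\,\p^{-1}\Im(\bar vQ),\qquad\|v\|_2\sim\|w\|_2 .
\end{equation}

\begin{proposition}\label{prop:lin}
With $A$ as in \eqref{A},
\begin{equation}\label{veq}
(S+B\p_y)v=\cM(Q,A)v+\cR,\qquad|\cR|\ls(1+|q|^2)(|v|+\cE).
\end{equation}
\end{proposition}

\begin{proof}
We write $\equiv$ for equality up to a pointwise error $O((1+|q|^2)(|w|+\cE))$. The quantities $\psi$, $\varpi$, $\dot L$ and $\dot\kappa=\av d\theta(w,q)$ are $O(\cE)$, and $|\psi_y|\ls|q||w|+\cE$.

\textbf{Step 1: the equation for $\psi$.} Since $d\omega=0$, \eqref{stress} gives
\[
\p_\tau\omega(w,q)=\p_y\big(\omega(w,U_\tau)-\dot\Sigma\big).
\]
Thus $\varpi\av\sigma$ is constant in time, and \eqref{oneform} shows that $\p^{-1}(\varpi\sigma)_\tau=O((1+|q|)\cE)$. By \eqref{Ueq},
\begin{align*}
\omega(w,U_\tau+bq)&=\sigma^2\ip w{D_yq}+\sigma^2|q|^2\ip pw-L^2dV(w),\\
\dot\Sigma&=\sigma^2\ip q{D_yw}+\sigma^2|q|^2\ip pw-L^2dV(w)-2L\dot LV .
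\end{align*}
Therefore, for some function $\gamma(\tau)$,
\begin{equation}\label{psit}
\psi_\tau+b\psi_y=\sigma^2\big(\p_y\ip wq-2\ip q{D_yw}\big)+\gamma+O((1+|q|)\cE).
\end{equation}
Differentiate $\int\sigma^{-1}\psi=0$ in $\tau$. Use \eqref{oneform} and \eqref{psit}, and integrate by parts. This gives
\[
\gamma\int\sigma^{-1}=2\int\sigma\ip q{D_yw}+O(\cE).
\]
On the other hand $E=\int\frac{\sigma|q|^2}{2L}+\frac{LV}\sigma\,dy$, so $\int\sigma\ip q{D_yw}=L\dot E+O(\cE)$. Hence $\gamma=O(\cE)$. Since $\psi_{yy}\equiv\sigma^2\p_y\Im(\bar wq)$, we conclude that
\begin{equation}\label{psiS}
\psi_\tau+b\psi_y-i\psi_{yy}\equiv\sigma^2\big(\p_y(\bar qw)-2\ip q{D_yw}\big).
\end{equation}

\textbf{Step 2: cancellation of the quadratic terms.} Apply $D_\mu$ to \eqref{Ueq}. Commuting $D_\mu$ with $D_y$ produces a curvature term $O(|q|^2|w|)$, so
\[
\cL w\equiv-\dot bq+2ip\ip q{D_yw}-ip\,\p_y(\bar qw).
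\]
Also $\cL(\psi\beta)\equiv(\psi_\tau+b\psi_y-i\psi_{yy})\beta+\psi\cL\beta$. By \eqref{psiS} and the choice of $\beta$,
\[
\cL(w+\psi\beta)\equiv-\dot bq+\psi\cL\beta .
\]

\textbf{Step 3: the remaining terms.} We have $\nabla_X\beta=\beta_1X+\beta_2\bar X$ with $\beta_2=i\sigma^{-2}(h-p^2)$. By \eqref{Ueq}, the terms $\beta_1D_yq$ cancel in $\cL\beta$, and
\[
\cL\beta=-i(2\beta_2+p\beta)\ol{D_yq}+\cP_2=2\sigma^{-2}\bar\Gamma\,\ol{D_yq}+\cP_2 .
\]
As $\bar A=2\bar\Gamma F\sigma^{-1}\bar q$, it follows that $F\psi\cL\beta\equiv\p_y(\bar A\sigma^{-1}\psi)$.

Finally, $D_yw=F^{-1}v_y+O((1+|q|)(|w|+\cE))$, so \eqref{B} gives
\[
\dot b=\p^{-1}\Im(2\Gamma qD_yw)+O(\cE)=\p^{-1}\Im(Av_y)+O(\cE).
\]
Lemma \ref{lem:gauge} and \eqref{psi} now yield \eqref{veq}.
\end{proof}

\begin{lemma}\label{lem:W0}
Suppose that $\|Q\|_Z+\|A\|_{W^r}\le\Lambda$ on $I$, with $\Lambda\ge1$. Let $\cE_*=\sup_I\cE$. Then $\|v\|_{W^0}\ls\Lambda^{70}\cE_*$.
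\end{lemma}

\begin{proof}
By \eqref{veq}, $Sv=g_0-Q\p^{-1}\Im(Av_y)$ with $\|g_0\|_{L^\infty H^{-1}}\ls\cE_*$. Decompose $Av_y$ by Lemma \ref{lem:dec}, and put $\Lambda'=\Lambda^2\|v\|_{W^0}$. Given $M$, set $M'=M^{9/10}$ and
\[
\Psi=\p^{-1}\Im\sum_{n>M'}\zeta_n,\qquad\tilde v^M=P_{\le M}(v+Q\Psi).
\]
Since $1+r>\frac43$, we have $\|P_{\le M}v-\tilde v^M\|_{L^\infty L^2}\ls\Lambda'M^{-6/5}$. Moreover,
\[
S\tilde v^M=P_{\le M}\Big(g_0-Q\p^{-1}\Im g-Q\p^{-1}\Im\sum_{n\le M'}\p_\tau\zeta_n-i(Q\Psi)_{yy}+Q_\tau\Psi\Big).
\]
In $L^4H^{-r}$, the first four terms are bounded by
\[
M^{1-r}\cE_*,\qquad\Lambda',\qquad\Lambda'M'^{\,1-r},\qquad\Lambda'M^{2-r-6/5}.
\]
For the second we used $L^6\cdot L^2\subset L^{3/2}\subset H^{-r}$.

For the last term, note that $\|P_NQ_\tau\|_2\ls\Lambda N^{2-r}$. The frequencies $N\le16M$ contribute $O(\Lambda'M^{2-r-6/5})$. If $N>16M$, only the frequencies $\sim N$ of $\Psi$ occur, and these come from $n\gtrsim N$. By Bernstein's inequality, their total contribution in $L^1_y$ is at most
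\[
C\Lambda'\sum_n\sum_{N\ls n}N^{3/2-r}n^{-1-r}\ls\Lambda'.
\]
So it is $O(\Lambda'M^{1/2-r})$ in $H^{-r}$.

With $\tilde v^M$, the bracket in the definition of $W^0$ is therefore $O(\cE_*+\Lambda'M^{-1/30})$. We use this for $M\ge M_0$, and the zero function for $M<M_0$. The result is
\[
\|v\|_{W^0}\ls M_0^{7/6}\cE_*+\Lambda^2M_0^{-1/30}\|v\|_{W^0}.
\]
Take $M_0$ to be a large multiple of $\Lambda^{60}$.
\end{proof}

\begin{corollary}\label{cor:lip}
After decreasing $T_0$ in Proposition \ref{prop:apriori}, any two of its solutions satisfy
\[
\sup_{0\le\tau\le T_0}\|U-\tilde U\|_2\ls_R\|U(0)-\tilde U(0)\|_{H^1}.
\]
\end{corollary}

\begin{proof}
We may assume that the right-hand side is small. Then the segment joining the two data has range in a fixed compact subset of $\Omega$. Let $U^\mu$ be the solutions with data on this segment. They are $C^1$ in $\mu$ by Lemma \ref{lem:smooth}. Pair \eqref{veq} with $v$. By \eqref{str}, Proposition \ref{prop:quad} and Lemma \ref{lem:W0},
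\[
\|v(\tau)\|_2^2\le\|v(0)\|_2^2+C_R(T_0^{1/2}+T_0^\epsilon)\cE_*^2 .
\]
For small $T_0$ this gives $\cE_*\ls\|w(0)\|_2+|\dot E|\ls\|U(0)-\tilde U(0)\|_{H^1}$. Integrate in $\mu$.
\end{proof}

\section{Local well-posedness: Proof of Theorem \ref{thm:wp}}\label{sec:wp}
Choose $r\in(\frac13,\frac12)$ with $r\le s-1$. The inverse $X(\tau,\cdot)$ of $Y(t,\cdot)$ and the time $t$ are recovered from $U$ by $X(0,0)=0$ and
\begin{equation}\label{back}
X_y=L/\sigma(U),\qquad\frac d{d\tau}\av(X-y)=-\av\big((\ip p{iq}+b)X_y\big),\qquad\frac{dt}{d\tau}=L^2 .
\end{equation}
We use two standard facts. Composition with a bi-Lipschitz map is bounded on $H^r$. Inversion of $H^{s+1}$ circle diffeomorphisms is continuous, and so is the composition of an $H^s$ function with such a diffeomorphism \cite{IKT}.

\subsection{Existence and continuity}
The map $u_0\mapsto U(0)$ is continuous in $H^s$ and sends $\mathcal B$ to a bounded subset of $H^{1+r}$. Since $L\sim1$, Proposition \ref{prop:apriori} gives Definition \ref{def:wp}(1).

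Let smooth data $u_0^j\in\mathcal B$ converge in $H^s$ to $u_0\in\mathcal B$. Then $\p_yU^j(0)$ converges in $H^{s-1}$. So it is bounded in a norm $\|\cdot\|_\fm$ with $\fm_N/N^{s-1}\to\infty$. By Proposition \ref{prop:apriori}, the high frequencies of $U^j$ are uniformly small in $C([0,T_0];H^s)$. By Corollary \ref{cor:lip}, $U^j$ is Cauchy in $C([0,T_0];L^2)$. Hence it converges in $C([0,T_0];H^s)$.

By \eqref{back}, $X^j$ converges in $C([0,T_0];H^{s+1})$ and $t^j$ converges in $C^1$. Thus $u^j$ converges in $C([0,T];H^s)$. Interlacing two sequences shows that the limit depends only on $u_0$, and a diagonal argument shows that it depends continuously on $u_0$. The right-hand side of \eqref{QNLS} is continuous from $H^1$ to $H^{-1}$, so the limit is a solution. This proves (2).

\subsection{H\"older dependence}
It suffices to consider smooth data. Both $u$ and $U$ are uniformly bounded in $H^{1+r}$. On such bounded sets, each of the $L^2$, $L^\infty$ and $H^1$ distances is bounded by a power of any other.

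The functions $U$ and $X$ are uniformly H\"older in $(\tau,y)$, because $U_\tau$ is bounded in $H^{-1}$. The maps $X(\tau,\cdot)$ and $t(\cdot)$ are uniformly bi-Lipschitz. By \eqref{back}, they depend in a Lipschitz way, for the uniform norm, on $U\in C([0,T_0];H^1)$. It follows that $u_0\mapsto U(0)$ and $U\mapsto u$ are H\"older for these distances. Corollary \ref{cor:lip} then gives (3). \qed

\section{Ill-posedness below $H^{4/3}(\T)$: Proof of Theorem \ref{thm:ill}}\label{sec:ill}
We may assume $s>1$. Fix $\delta>0$, small compared with $\frac43-s$ and with an absolute constant, and take $r=\frac13+\delta$. Let $k$ be a large integer, let $n\sim k^{1/\delta}$ be a multiple of $k$, and set
\[
N=n^2/k-n\in n\Z,\qquad e_\xi=e^{i(\xi y-\xi^2\tau)} .
\]
The symbols $\ls_*$ and $O_*$ allow an extra factor $k^C$, with $C$ absolute. We take $\delta$ so small that all such factors below are at most $n^{1/100}$.

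By \eqref{nondeg} and \eqref{Gamma}, $c_*=2\Gamma(z_*)/\sigma(z_*)$ is nonzero. Define $\varepsilon_1,\varepsilon_2>0$ by
\begin{equation}\label{amp}
\varepsilon_1=k^{3/2}n^{-1/3},\qquad\frac{n-k}{2k}|c_*|\varepsilon_1\varepsilon_2=k^2 .
\end{equation}
Then $\varepsilon_2\sim k^{3/2}n^{-2/3}$. Put $\alpha_1(0)=\varepsilon_1|c_*|/c_*$ and $\alpha_2(0)=\varepsilon_2$, and take
\[
U(0)=z_*+(\rho\sigma)(z_*)^{-1/2}\,\p^{-1}\big(\alpha_1(0)e^{iny}+\alpha_2(0)e^{iNy}\big).
\]
This tends to $z_*$ in $H^s$, and so does the corresponding $u_0$. By uniqueness, the solution is $2\pi/n$-periodic.

\subsection{The two-mode solution}
Let
\[
z_0(\tau)=\av U,\qquad c_0=2\Gamma(z_0)/\sigma(z_0),\qquad\nu_1=\av\cV_1,\qquad\alpha_j(\tau)=\alpha_j(0)e^{\int_0^\tau\nu_1},
\]
and define
\[
Q^0=\alpha_1e_n+\alpha_2e_N,\qquad A^0=c_0Q^0,\qquad B^0=\tfrac12\p^{-1}\Im(c_0\alpha_1^2e_n^2).
\]

\begin{lemma}\label{lem:bg}
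The solution exists for $0\le\tau\le1/k$. There $|z_0'|+|\nu_1|\ls1$, $\|U-z_*\|_\infty+\|\Theta\|_\infty\ls1/k$, and
\begin{equation}\label{bg}
\begin{gathered}
\|Q\|_\infty+\|c-c_0\|_{W^{1,\infty}}\ls\varepsilon_1,\qquad n\|B\|_\infty+\|B_y\|_\infty\ls\varepsilon_1^2,\\
\|Q-Q^0\|_2\ls_*n^{-1},\qquad\|B-B^0\|_2\ls_*n^{-7/3},\qquad\|Q\|_{H^j}\ls_j\varepsilon_2N^j\quad(j\ge1).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Assume that $\|Q\|_\infty\le4\varepsilon_1$ and that $U$ stays near $z_*$. The $H^j$ bounds follow from \eqref{en}, and $|z_0'|\ls1$ follows from \eqref{oneform}.

For $2\pi/n$-periodic functions, $\|\p^{-1}g\|_\infty\ls n^{-1}\|g\|_1$. Hence $U-z_0$, $\Theta$, $L-\sigma(z_0)$ and $c-c_0$ are $O(\varepsilon_1/n)$, and the first line of \eqref{bg} holds. Moreover $\cV_j=\nu_j+O(\varepsilon_1^2)$, where $\nu_1$ is bounded and $\nu_2$ is a smooth function of $z_0$.

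The real-linear operator $\mathcal Tg=(S+B\p_y)g-\cV_1g-\cV_2\bar g$ satisfies
\begin{equation}\label{T}
\|g\|_{L^\infty L^2}\ls\|g(0)\|_2+\|\mathcal Tg\|_{L^1L^2}.
\end{equation}
Split $Q=Q_1+Q_2$, with $\mathcal TQ_j=0$ and $Q_2(0)=\varepsilon_2e^{iNy}$. Then $Q_1(0)=\alpha_1(0)e^{iny}+O(\varepsilon_1^2/n)$, and
\[
\mathcal T\Big(\alpha_1e_n+\frac{\nu_2\bar\alpha_1\bar e_n}{2in^2}\Big)=O(\varepsilon_1^3).
\]
So \eqref{T} gives $\|Q_1-\alpha_1e_n\|_2\ls\varepsilon_1^3$.

Let $M=n/\varepsilon_1$, so that $n\ll M\ll N$. Apply $P_{\le M}$ to \eqref{Qeq2}, with $Q_2$ in place of $Q$. Gronwall's inequality gives
\[
\|P_{\le M}Q_2\|_2\ls(M\|B\|_\infty+\varepsilon_1^2)\varepsilon_2\ls\varepsilon_1\varepsilon_2 .
\]
Hence $\|\p^{-1}(e_nQ_2)\|_2\ls\varepsilon_1\varepsilon_2/n$. Also,
\[
\Gamma q^2=\tfrac12cQ^2=\tfrac12c_0\alpha_1^2e_n^2+c_0\alpha_1e_nQ_2+O_*(n^{-4/3})\quad\text{in }L^1,
\]
and $L^2\ip pG$ is constant in $y$ up to $O(\varepsilon_1/n)$. This proves the bound on $B-B^0$.

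Consequently,
\[
\mathcal T(\alpha_2e_N)=iN\alpha_2B^0e_N-\nu_2\bar\alpha_2\bar e_N+O_*(n^{-1})\quad\text{in }L^2 .
\]
The explicit terms are multiples of $e_Ne_n^2$, $e_N\bar e_n^2$ and $\bar e_N$. Their coefficients are $O(1)$, and so are the time derivatives of these coefficients. The operator $S$ multiplies each of the three exponentials by a constant of modulus $\gtrsim nN$. Dividing by these constants gives correctors of size $O_*(n^{-3})$, which remove the explicit terms up to $O_*(n^{-2})$. By \eqref{T}, $\|Q_2-\alpha_2e_N\|_2\ls_*n^{-1}$.

Finally, let $M=n^{13/6}$. Bernstein's inequality for frequencies in $n\Z$ gives
\[
\|Q-Q^0\|_\infty\ls(M/n)^{1/2}\big(\|Q-Q^0\|_2+M^{-2}\|Q-Q^0\|_{H^2}\big)\ls_*n^{-5/12}.
\]
This improves the bootstrap assumptions, and Lemma \ref{lem:smooth} continues the solution.
\end{proof}

\subsection{Reduction to three modes}
For $v=\sum x_\xi(\tau)e_\xi$, put
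\[
\bx=\big(x_{k-n},\ x_{N+k},\ e^{2ik^2\tau}\bar x_{N-k}\big),\qquad
H=\begin{pmatrix}0&-1&1\\-1&0&0\\-1&0&2\end{pmatrix}.
\]
Let $v^\perp$ be the sum of the remaining modes.

\begin{lemma}\label{lem:step}
Let $I=[\tau_0,\tau_1]\subset[0,1/k]$ with $|I|\le k^{-2}$. Consider any smooth solution with range near $z_*$ that satisfies \eqref{bg} on $I$, with $c_0,Q^0,B^0$ as above. Let $v$ be as in Proposition \ref{prop:lin}. Then, for $\tau\in I$,
\begin{align*}
\bx(\tau)&=e^{ik^2(\tau-\tau_0)H}\bx(\tau_0)+O(k^{-1}\cE(\tau_0)),\\
\|v^\perp(\tau)\|_2^2&=\|v^\perp(\tau_0)\|_2^2+O(k^{-1}\cE(\tau_0)^2).
\end{align*}
\end{lemma}

\begin{proof}
Let $\cE_*=\sup_I\cE$. We pair \eqref{veq} with $z=v$, and with $z=\cE_*e_\xi$ and $z=i\cE_*e_\xi$ for $\xi\in\{k-n,N\pm k\}$. We then integrate over $[\tau_0,\tau]$. A term is called negligible if it is $O(k^{-1}\cE_*^2)$. The term $\cR$ is negligible, since $|I|\le k^{-2}$.

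\textbf{Step 1: replacing $(Q,A)$ by $(Q^0,A^0)$.} Interpolation between $L^2$ and $H^1$ gives $\|Q-Q^0\|_{H^r}\ls_*n^{-2/9}$. With \eqref{Qeq2}, this shows that $\|Q-Q^0\|_Z\ls_*n^{-2/9}$ and $\|Q\|_Z\ls_*1$. Lemma \ref{lem:prod}, applied to $g=c-c_0$, then gives $\|A-A^0\|_{W^r}\ls_*n^{-2/9}$. By Lemma \ref{lem:W0}, $\|v\|_{W^0}+\|z\|_{W^0}\ls_*\cE_*$. So, by Proposition \ref{prop:quad}, replacing $\cM(Q,A)$ by $\cM(Q^0,A^0)$ has a negligible cost.

We shall integrate by parts using the crude bound
\begin{equation}\label{crude}
\|P_{\le2N}Sv\|_2\ls\big(1+N\|B\|_\infty+\|Q\|_\infty\|A\|_{H^1}\big)\cE_*\ls_*n\,\cE_* .
\end{equation}
It controls the time derivatives of the $x_\xi$, $|\xi|\le2N$, in $\ell^2$.

\textbf{Step 2: the transport term.} For $z=v$, and for $\xi=k-n$, it is negligible by the first line of \eqref{bg}. Let $\xi=N\pm k$. The part $B-B^0$ is negligible, because $N\|B-B^0\|_2\ls_*n^{-1/3}$. The part $B^0$ couples $x_\xi$ to $x_{\xi\pm2n}$, with coefficients $O_*(n^{1/3})$ that oscillate at a frequency $\gtrsim nN$. It is negligible after an integration by parts using \eqref{crude}.

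\textbf{Step 3: the non-resonant terms.} Expand \eqref{form}. Let $N_1,N_2\in\{n,N\}$ be the frequencies taken from $Q^0$ and $A^0$, and let $\varepsilon,\varepsilon'\in\{\varepsilon_1,\varepsilon_2\}$ be their amplitudes. The terms are indexed by $j\ne0$ and a sign. Each couples the mode $j-N_2$ of one of $z,v$ with the mode $N_1\pm j$ of the other. Its coefficient and the time derivative of that coefficient are $O(\varepsilon\varepsilon'|j-N_2|/|j|)$, and it oscillates with frequency
\[
\Delta=N_2^2+(j-N_2)^2-2jN_1\mp j^2 .
\]
By the Cauchy--Schwarz inequality, a sum over $j$ is controlled by its largest coefficient. Hence the range $|j|\ge N_2/10$ is negligible.

Let $|j|<N_2/10$. If $N_1\le N_2$, then $|\Delta|\ge N_2^2$. If $(N_1,N_2)=(N,n)$, then
\[
\Delta=\frac{2n^2}k(k-j)\qquad\text{or}\qquad\Delta=\frac{2n^2}k(k-j)+2j^2,
\]
so $|\Delta|\ge n^2/k$ unless $j=k$. Apart from that case, the coefficient divided by $|\Delta|$ is $O_*(n^{-5/3})$. These terms are negligible after an integration by parts using \eqref{crude}.

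\textbf{Step 4: the resonant terms.} Let $g_k=\frac{n-k}{2k}$ and $\tilde\alpha=c_0\alpha_1$. The terms with $(N_1,N_2,j)=(N,n,k)$ give the system
\begin{align*}
x_{k-n}'&=ig_k\ol{\tilde\alpha}\,\big(\alpha_2e^{2ik^2\tau}\bar x_{N-k}-\bar\alpha_2x_{N+k}\big),\\
x_{N+k}'&=-ig_k\tilde\alpha\alpha_2\,x_{k-n},\\
x_{N-k}'&=ig_k\ol{\tilde\alpha}\alpha_2\,e^{2ik^2\tau}\bar x_{k-n}.
\end{align*}
On $[0,1/k]$ we have $\tilde\alpha=|c_*|\varepsilon_1(1+O(1/k))$ and $\alpha_2=\varepsilon_2(1+O(1/k))$. So \eqref{amp} and the previous steps give
\[
\bx\Big|_{\tau_0}^\tau=\int_{\tau_0}^\tau ik^2H\bx+O(k^{-1}\cE_*),\qquad
\|v\|_2^2\Big|_{\tau_0}^\tau=4\pi\Re\int_{\tau_0}^\tau\bar\bx\cdot ik^2H\bx+O(k^{-1}\cE_*^2).
\]
By Gronwall's inequality, the first identity gives the formula for $\bx$, with $\cE_*$ in the error. Inserting it in the second shows that $\|v\|_2^2-2\pi|\bx|^2$ changes by $O(k^{-1}\cE_*^2)$. Together these imply $\cE_*\ls\cE(\tau_0)$, and the lemma follows.
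\end{proof}

\subsection{Completion of the proof}
The characteristic polynomial of $H$ is $\lambda^3-2\lambda^2+2$, which has exactly one real root. So $iH$ is diagonalizable, and its eigenvalues have real parts $\lambda_0,0,-\lambda_0$ with $\lambda_0>0$. Let $\lambda$ be the eigenvalue with real part $\lambda_0$. Let $\ell_1,\ell_2,\ell_3$ be the coordinates of $\bx$ in an eigenbasis, with $\ell_1$ corresponding to $\lambda$.

Choose $w_*$ with frequencies in $\{k-n,N\pm k\}$ such that $(\ell_1,\ell_2,\ell_3)(w_*)=(1,0,0)$ at $\tau=0$. Fix $m_0\ge200$. Let $U^\mu$ be the solution with
\[
U^\mu(0)=U(0)+\mu w_*,\qquad0\le\mu\le\mu_0=n^{-m_0}.
\]
The gradient of $E$ at $U(0)$ is $2\pi/n$-periodic, and $w_*$ has no frequency in $n\Z$. Hence $\dot E=0$ at $\mu=0$, and $\dot E=O(\mu_0N^2)$ for all $\mu$.

Suppose that, on an initial subinterval of $[0,1/k]$ and for all $\mu$,
\begin{equation}\label{boot}
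\|U^\mu-U\|_2\le n^{-100},\qquad\|Q^\mu\|_\infty\le1 .
\end{equation}
Then \eqref{en} gives $\|Q^\mu\|_{H^j}\ls\varepsilon_2N^j$. By interpolation, $\|U^\mu-U\|_{H^3}\ls n^{-40}$. Thus each $U^\mu$ satisfies \eqref{bg}, and Lemma \ref{lem:step} applies.

Let $\tau_l=lk^{-2}$, and let $\mathcal N_l$ be the maximum of $|\ell_1|,|\ell_2|,|\ell_3|,\|v^\perp\|_2,|\dot E|$ at time $\tau_l$. Then $\mathcal N_0\ls1$ and
\[
\mathcal N_{l+1}\le\big(e^{\lambda_0}+Ck^{-1/2}\big)\mathcal N_l,\qquad
\ell_1(v(\tau_{l+1}))=e^\lambda\ell_1(v(\tau_l))+O(k^{-1}\mathcal N_l).
\]
For $l\ls_{m_0}\log n$ it follows that $\mathcal N_l\ls e^{\lambda_0l}$ and $\ell_1(v(\tau_l))=e^{\lambda l}\big(\ell_1(v(0))+o(1)\big)$. By \eqref{psi}, $v$ equals $(\rho\sigma)(z_*)^{1/2}$ times the coordinate derivative $\p_\mu U^\mu$, up to an error $o(\|v\|_2)$ in $L^2$. Therefore, uniformly in $\mu$,
\[
\sup_{\tau\le\tau_{l+1}}\|\p_\mu U^\mu\|_2\ls e^{\lambda_0l},\qquad\ell_1(\p_\mu U^\mu(\tau_l))=e^{\lambda l}(1+o(1)).
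\]
Choose $l$ with $\mu_0e^{\lambda_0l}\sim n^{-101}$. Then $\tau_{l+1}<1/k$ for large $k$. Integrating the first estimate in $\mu$ improves \eqref{boot}. By continuity and Lemma \ref{lem:smooth}, the family exists and satisfies \eqref{boot} on $[0,\tau_{l+1}]$. Integrating the second estimate gives
\begin{equation}\label{sep}
\|U^{\mu_0}(\tau_l)-U(\tau_l)\|_2\gtrsim n^{-101}.
\end{equation}

It remains to return to the original variables. Let $u,\tilde u$ correspond to $U,U^{\mu_0}$. Let $t_*$ be the smaller of their two values of $t(\tau_{l+1})$, so that $t_*\to0$. The two functions $L$ differ by $O(n^{-100})$, so both values of $t(\tau_l)$ are less than $t_*$.

Both solutions are bounded in $C^1_x$. By the formula $L^2Y_t=\ip p{iq}+b$, the maps $Y$ and $\tau$ depend in a Lipschitz way on $u\in C_tC^1_x$. Also $|u_t|+|\tilde u_t|\ls N^2$. Hence \eqref{sep} implies
\[
\|u-\tilde u\|_{C([0,t_*];C^1)}\gtrsim n^{-105}.
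\]
Each Sobolev norm of $u$ and $\tilde u$ is bounded by a power of $n$ that does not depend on $m_0$. Interpolating between $H^{-m}$ and $H^{m+4}$, we get
\[
\|u-\tilde u\|_{C([0,t_*];H^{-m})}\gtrsim n^{-C_m},\qquad\text{whereas}\qquad\|u(0)-\tilde u(0)\|_{H^m}\ls n^{C_m-m_0}.
\]
Here $C_m$ is independent of $m_0$. Take $m_0>C_m(1+1/\vartheta)$ and let $k\to\infty$. \qed

\appendix
\section{Smooth solutions}
The following facts are classical; compare \cite{BDD,BMM}. We recall the argument, since our coefficients are more general.

\begin{lemma}\label{lem:smooth}
Smooth data with values in $\Omega$ give a unique smooth solution of \eqref{QNLS}. It continues as long as its $H^3$ norm stays bounded and its range stays in a compact subset of $\Omega$. A smooth one-parameter family of data gives a family of solutions that is $C^1$ in the parameter, with values in smooth functions.
\end{lemma}

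\begin{proof}
For $j\ge3$, the function $W=\p_x^ju$ satisfies
\[
W_t=ia\big(W_{xx}+(\log(\rho a^j))_xW_x\big)+b_0W_x+\cR_j,\qquad\|\cR_j\|_2\le C(\|u\|_{W^{2,\infty}})(1+\|u\|_{H^j}),
\]
where $b_0=-2a\Im(u_x\p_z\log\rho)$ is real. The first term is skew-adjoint for the weight $\rho a^{j-1}$. Hence
\[
\frac d{dt}\int\rho a^{j-1}|W|^2\le C(\|u\|_{H^3})(1+\|u\|_{H^j}^2).
\]
This bound is uniform if $i$ is replaced by $i+\epsilon$ in \eqref{QNLS}, because the added dissipation absorbs the new first order term. Parabolic regularization gives existence and the continuation criterion.

The weight $\rho/a$ gives an $L^2$ estimate for the linearized equation, and higher derivatives are estimated as above. The same weight applies to a difference $d$ of two solutions. Its equation has one more term, of size $O(|d_x|^2)$, and $\|d_x\|_4^2\ls\|d\|_2\|d_{xx}\|_\infty$. This gives uniqueness.

If the parameter changes by $\epsilon$, then $d=O(\epsilon)$ in $L^2$. By interpolation, $d=O(\epsilon^{3/4})$ in $H^3$. So $d$ solves the linearized equation up to $O(\epsilon^{3/2})$ in $L^2$. Interpolating once more gives differentiability in every $H^j$. The derivative is continuous in the parameter by the same estimates.
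\end{proof}

\end{document}
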